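# Bounded Sobolev norms for almost every period: Floquet stability without smallness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study linear Schrödinger equations with a smooth time-periodic potential of arbitrary size. On flat tori of any dimension, on Zoll manifolds, and for anharmonic oscillators, we prove that outside a set of periods of Hausdorff dimension zero the Floquet spectrum is pure point, the equation is reducible, and all Sobolev norms of smooth solutions are bounded for all time. On an arbitrary compact manifold we prove that, for almost every period, each smooth solution is almost periodic or has polynomial growth along a sequence of times. The proofs use no KAM iteration. We also show that neither periodicity nor the exceptional set can be dropped. In particular, the forced anharmonic oscillator of Haus and Maspero can grow faster than any prescribed subpolynomial function, for all large times and at fixed $\hbar$.

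## 1. Introduction

Haus and Maspero [HM] study the forced anharmonic oscillator
$$
i\partial_t\psi=\Big(-\tfrac12\Delta+\tfrac1{2l}\sum_{j=1}^d x_j^{2l}+\beta(t)x_1\Big)\psi,\qquad l\ge2. \tag{1.1}
$$
Here any fixed $\hbar>0$ has been scaled to $1$. They obtain logarithmic growth of Sobolev norms up to times of order $|\log\hbar|^{1/2}$, and point out that growth for all times is unknown. They also ask how far the classical theory carries over to the quantum system. Classically, if $\beta$ is smooth and periodic, then all solutions of $\ddot q+q^{2l-1}=\beta(t)$ are bounded, however large $\beta$ is [Mo, DZ].

The quantum version of this last statement is a case of a basic problem going back to [EV, Be]: *does a confined quantum system under periodic forcing have bounded energy?*

### Previous results

**Small or rapidly oscillating forcing.** KAM theory gives reducibility and bounded norms for most frequencies. This is known for rotors and anharmonic oscillators [Be, DS, BG, LY, Ba], on $\mathbb T^d$ for analytic potentials [EK], and on Zoll manifolds [FGN]. See [FM] for fast driving and [W1] for a resonant example.

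**Forcing of arbitrary size.** For systems with increasing spectral gaps, Howland [Ho] excluded absolutely continuous Floquet spectrum. He obtained pure point spectrum after a random perturbation of the unperturbed eigenvalues. The best general dynamical estimate is the subpolynomial bound
$$
\|\psi(t)\|_r\le C_{r,\varepsilon}(1+t)^\varepsilon\|\psi(0)\|_r
\qquad\text{for all } r\ge0,\ \varepsilon>0,\ t\ge0. \tag{SP}
$$
It was proved in various settings in [Ne, B2, De, MR, BGMR, BM, BL]. Under analyticity assumptions there are logarithmic bounds [B1, W2, MR], and Bourgain [B1] showed that growth can occur on the circle.

To my knowledge, boundedness for almost every frequency was not known for general large potentials, even on the circle or for $p^2+x^4+\lambda x\cos\omega t$.

### New results

Consider
$$
i\partial_t\psi=H(t/T)\psi,\qquad H(s)=H_0+V(s),\quad s\in\mathbb R/\mathbb Z, \tag{1.2}
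$$
with $V$ smooth in $s$. Put $\|u\|_r=\|(1+H_0)^{r/2}u\|$, let $\mathcal H^r$ be the corresponding space, and let $\mathcal H^\infty=\bigcap_r\mathcal H^r$. Write $\mathcal U(t)$ for the evolution from time $0$ to time $t$, and $U_T=\mathcal U(T)$.

**Theorem A (stability).** *Consider any of the following systems, with no restriction on the size of $V$.*

1. *$H_0=-\Delta$ on a flat torus of any dimension, a Zoll manifold, or a compact simply connected Lie group with a bi-invariant metric, and $V(s,x)$ is real and smooth.*
2. *$H_0=-\frac12\Delta+\frac1{2l}|x|^{2l}$ on $\mathbb R$ or $\mathbb R^2$, with $l\ge2$, and $V$ is a real polynomial in $x$ of degree less than $2l$. On $\mathbb R$, $V$ may instead be real, smooth and compactly supported.*
3. *Equation (1.1) in any dimension, with $\beta(t)=b(t/T)$ and $b$ smooth and $1$-periodic.*

*There is a set of Hausdorff dimension zero such that, for every $T>0$ outside it:*

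- *$U_T$ has an orthonormal basis of eigenvectors in $\mathcal H^\infty$.*
- *For all $r\ge0$ and $\varepsilon>0$,*
$$\sup_{t\in\mathbb R}\|\psi(t)\|_r\le C_{r,\varepsilon}\|\psi(0)\|_{r+\varepsilon}.$$
- *The equation is reducible: $\mathcal U(t)=\Phi(t)e^{-itH_F}$, where $H_F$ is self-adjoint with pure point spectrum and $\Phi$ is unitary and $T$-periodic. The operators $\Phi(t)^{\pm1}$ and $e^{-itH_F}$ are bounded from $\mathcal H^{r+\varepsilon}$ to $\mathcal H^r$, uniformly in $t$.*

This follows from an abstract principle, Theorem 2 below: outside a set of periods of dimension zero, (SP) implies boundedness. There is also a version for individual solutions, which needs no integrability.

**Theorem B (a gap in the possible growth rates).** *Let $H_0=-\Delta$ on any closed Riemannian manifold of dimension $d$, and let $V(s,x)$ be real and smooth. For almost every $T$, every smooth solution of (1.2) is almost periodic in $\mathcal H^1$, and so has bounded energy, or satisfies*
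$$
\limsup_{t\to+\infty}\ t^{-1/(48d+32)}\,\|\psi(t)\|_{2d+2}=\infty .
$$

The last theorem shows that the hypotheses of Theorem A are needed.

**Theorem C (growth).** *Let $G:[0,\infty)\to[1,\infty)$ be nondecreasing, with $G(t)=O(t^\varepsilon)$ as $t\to\infty$ for every $\varepsilon>0$.*

*(a) For every normalized $\psi_0\in\mathcal H^\infty$ there is a smooth real $\beta$, tending to zero with all its derivatives, such that the solution of (1.1) satisfies $\|\psi(t)\|_r\ge G(t)^r$ for all large $t$ and all $r\ge1$.*

*(b) Let $H_0=-\frac12\partial_x^2+\frac1{2l}x^{2l}$ on $\mathbb R$, with $l\ge2$. Let $\mathcal V$ be the Fréchet space of smooth real $V(s,x)$ supported in $|x|\le1$. For each $V$ in a residual subset of $\mathcal V$, there is a residual set of periods $T$ for which some solution of (1.2) with datum in $\mathcal H^\infty$ satisfies $\limsup_{t\to\infty}\|\psi(t)\|_1/G(t)=\infty$.*

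Part (a) gives the infinite-time growth left open in [HM], and shows that (SP) is optimal for (1.1). Part (b) shows that the exceptional set in Theorem A can be residual.

The exceptional set depends on $V$ and is not explicit. Unlike perturbative KAM results, Theorem A loses $\varepsilon$ derivatives and does not cover quasi-periodic forcing.

### Method

As $T$ varies, an eigenvalue of $U_T$ rotates with speed equal to the mean energy of its eigenvector. States with different mean energies should therefore rarely be in resonance. Proposition 3 proves this for approximate eigenvectors, with no information on the spectrum.

If a solution grows slowly, its time averages at successive scales are approximate eigenvectors. Their mean energies then differ by summable amounts, and compactness produces true eigenvectors.

The use of a monotone parameter is in the spirit of spectral averaging [SW, Ho]. The principle that slow transport forces localization is due to Germinet and Klein [GK] for random operators, where it is proved by multiscale analysis. Step 1 of Section 4 is a variant of Guarneri's argument [Gu].

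## 2. Abstract setting

Let $\Lambda\ge1$ be self-adjoint on a Hilbert space $\mathcal H$, whose inner product is linear in the first variable. Put $\|u\|_r=\|\Lambda^ru\|$, with corresponding spaces $\mathcal H^r$, and $P_L=\mathbf 1_{[1,L]}(\Lambda)$. Write $\|\cdot\|_{r\to r'}$ for operator norms and $\hat w=w/\|w\|$. We assume the following.

**(H1)** For some integer $\nu\ge1$, $\operatorname{rank}P_L\le CL^\nu$ for all $L\ge1$.

**(H2)** The operators $H(s)$, $s\in\mathbb R/\mathbb Z$, are symmetric, depend continuously on $s$ in $\mathcal L(\mathcal H^2,\mathcal H)$, and satisfy $\langle H(s)u,u\rangle\ge c\|u\|_1^2-C\|u\|^2$ with $c>0$.

**(H3)** The equation $i\partial_su=TH(s)u$ has a unitary propagator $U_T(s,s')$. On each $\mathcal H^r$, $r\ge0$, it is strongly continuous in $(s,s')$, and it is bounded uniformly for $s,s'\in[0,1]$ and $T$ in compact subsets of $(0,\infty)$.

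Thus $\mathcal U(t)=U_T(t/T,0)$ and $U_T=U_T(1,0)$. Throughout,
$$m=2\nu+2,\qquad q=4\nu+2 .$$

**Theorem 1.** *For every integer $K>q$ there is a set $\mathcal E_K\subset(0,\infty)$ of Hausdorff dimension at most $2q/(K-q)$ with the following property. Suppose $T\notin\mathcal E_K$, $\psi\in\mathcal H^m$, and*
$$
\|U_T^n\psi\|_m\le C(1+n)^{1/(4K+4)}\qquad(n\ge0). \tag{2.1}
$$
*Then $\psi=\sum_z\psi_z$, where $U_T\psi_z=z\psi_z$ and $\sum_z\|\psi_z\|_1<\infty$.*

The set $\mathcal E=\bigcap_K\mathcal E_K$ has Hausdorff dimension zero.

**Theorem 2.** *If $T\notin\mathcal E$ and (SP) holds for this $T$, then the three conclusions of Theorem A hold.*

No uniformity in $T$ of the constants in (SP) is required.

### Deduction of Theorems A and B

Take $\Lambda=(1+H_0)^{1/2}$. On a manifold, (H1) holds with $\nu=d$ by Weyl's law. On $\mathbb R^d$ it holds with $\nu=2d$, by comparison with the harmonic oscillator.

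In every case $V$ is smooth in $s$ with values in $\mathcal L(\mathcal H^{r+\sigma},\mathcal H^r)$, for some $\sigma<2$ and all $r$. This gives (H2). After adding a constant to $H$, it also gives $\|H(s)^ku\|\asymp\|u\|_{2k}$ for each integer $k\ge0$.

Existence and regularity of the propagator are standard; see [MR, BGMR, BL]. Along a smooth solution,
$$
\tfrac{d}{ds}\|H(s)^ku\|^2=2\operatorname{Re}\langle\partial_s(H^k)u,H^ku\rangle\le C_k\|H(s)^ku\|^2,
$$
with $C_k$ independent of $T$, and likewise backward in time. Interpolation gives the uniform bounds in (H3).

For the systems in Theorem A, (SP) is known for every perturbation of the stated type whose time derivatives are all bounded. In particular it holds for every $T$. The references are:

- flat tori: [BM, Theorem 1.1];
- Zoll manifolds, and polynomial perturbations on $\mathbb R$: [BGMR, §2.3];
- Lie groups, and the oscillator on $\mathbb R^2$: [BL, §3];
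- compactly supported perturbations on $\mathbb R$: [MR, Theorem 1.8].

Equation (1.1) reduces to $d=1$, because the energies of the other coordinates commute with the flow. So Theorem 2 gives Theorem A.

For Theorem B take $K=3q+1=12d+7$. Then $\mathcal E_K$ has dimension less than one, and $4K+4=48d+32$. Let $T\notin\mathcal E_K$. If the lim sup is finite, Theorem 1 gives $\psi(t)=\sum_z\mathcal U(t)\psi_z$, with convergence in $\mathcal H^1$ uniform for $t\in\mathbb R$. Each term is an exponential $e^{-i\lambda t}$ times a continuous $T$-periodic function. Hence $\psi$ is almost periodic. ∎

### Two preliminary facts

Adding a constant to $H$ changes solutions only by a phase. We therefore assume $\langle H(s)u,u\rangle\ge c\|u\|_1^2$. Define the *mean energy*
$$
a_T(u)=\langle A_Tu,u\rangle,\qquad A_T=\int_0^1U_T(s,0)^*H(s)U_T(s,0)\,ds .
$$
By symmetry and interpolation, $H(s)$ is bounded from $\mathcal H^1$ to $\mathcal H^{-1}$. So (H2) and (H3) give, locally uniformly in $T$,
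$$
\|A_Tu\|\le C\|u\|_2,\qquad C^{-1}\|u\|_1^2\le a_T(u)\le C\|u\|_1^2. \tag{2.2}
$$

Next, a unit vector with $\|u\|_1\le\rho$ satisfies $\|P_{2\rho}u\|^2\ge3/4$. Taking the trace of $P_{2\rho}$ shows:
$$
\text{an orthonormal family with }\|u\|_1\le\rho\text{ has at most }C\rho^\nu\text{ members.} \tag{2.3}
$$

## 3. Resonances between different mean energies are rare

Fix $K>q$. A unit vector $u$ is an *$R$-quasimode of $U_T$ at $z$*, where $|z|=1$, if
$$\|u\|_m\le R,\qquad\|(U_T-z)u\|\le R^{-K}.$$
Let $B_K(R)$ be the set of $T>0$ for which $U_T$ has two $R$-quasimodes $u,v$ at a common point $z$ with
$$|a_T(u)-a_T(v)|>1/R .$$

**Proposition 3.** *Let $I\subset(0,\infty)$ be a compact interval. For large $R$, the set $B_K(R)\cap I$ is covered by $C_IR^{2q}$ intervals of length $2R^{q-K}$.*

*Proof.* For $u,v\in\mathcal H^2$, differentiation gives
$$
\tfrac d{ds}\langle U_{T'}(s,0)u,U_T(s,0)v\rangle=-i(T'-T)\langle H(s)U_{T'}(s,0)u,U_T(s,0)v\rangle. \tag{3.1}
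$$
Integrating and taking the supremum over $\|v\|=1$, we obtain, for $T,T'\in I$ and $s\in[0,1]$,
$$
\|(U_{T'}(s,0)-U_T(s,0))u\|\le C|T'-T|\,\|u\|_2. \tag{3.2}
$$

Split $I$ into $O(R^{q+2})$ intervals of length at most $R^{-q-2}$. Fix one such interval $J$ and a point $S\in J$, and put $A=A_S$.

Let $T,T'\in J$ and $\|u\|_2,\|v\|_2\le R$. On the right of (3.1), replace $U_T$ by $U_S$ using (3.2). Then move $H(s)$ to the second factor and replace $U_{T'}$ by $U_S$. Each replacement changes the inner product by $O(|J|R^2)=O(R^{-q})$. Therefore
$$
\langle U_{T'}u,U_Tv\rangle-\langle u,v\rangle=-i(T'-T)\big(\langle Au,v\rangle+O(R^{-q})\big). \tag{3.3}
$$
In the same way, $a_T(u)=\langle Au,u\rangle+O(R^{-q})$.

Let $T_1,\dots,T_N\in J\cap B_K(R)$ have mutual distances at least $R^{q-K}$. Choose $u_j,v_j,z_j$ as in the definition of $B_K(R)$. For $j\ne k$,
$$\langle U_{T_j}u_j,U_{T_k}u_k\rangle=z_j\bar z_k\langle u_j,u_k\rangle+O(R^{-K}),$$
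and likewise for the $v$'s. Dividing (3.3) by $T_j-T_k$ gives
$$
\begin{aligned}
\langle Au_j,u_k\rangle&=\lambda_{jk}\langle u_j,u_k\rangle+O(R^{-q}),\\
\langle Av_j,v_k\rangle&=\lambda_{jk}\langle v_j,v_k\rangle+O(R^{-q}),
\end{aligned}
\qquad \lambda_{jk}=i\,\frac{z_j\bar z_k-1}{T_j-T_k}.
$$

The same number $\lambda_{jk}$ occurs in both lines, so it can be eliminated. Put $D=A\otimes1-1\otimes A$ and $w_j=u_j\otimes v_j$. For $j\ne k$,
$$
\langle Dw_j,w_k\rangle=\langle Au_j,u_k\rangle\langle v_j,v_k\rangle-\langle u_j,u_k\rangle\langle Av_j,v_k\rangle=O(R^{-q}).
$$
On the diagonal, the definition of $B_K(R)$ gives
$$|\langle Dw_j,w_j\rangle|\ge R^{-1}-O(R^{-q}).$$

Let $Q=P_{R^2}\otimes P_{R^2}$. Its rank $N_0$ is $O(R^{4\nu})=O(R^{q-2})$. We have $\|Dw_j\|\le CR$ and $\|(1-Q)w_k\|\le2R^{1-2m}$. Since $2-2m=-q$, the matrix
$$\Gamma_{jk}=\langle Dw_j,Qw_k\rangle$$
satisfies the same diagonal and off-diagonal estimates. Its rank is at most $N_0$.

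Suppose $N>N_0$, and take a principal submatrix of size $N_0+1$. In each row, the moduli of the off-diagonal entries sum to $O(R^{-2})$. The diagonal entry has modulus at least $1/(2R)$. For large $R$ the submatrix is strictly diagonally dominant, hence invertible. This contradicts the rank bound.

Thus $N\le N_0$. A maximal separated set then gives a cover of $J\cap B_K(R)$ by $O(R^{q-2})$ intervals of length $2R^{q-K}$. Summing over $J$ finishes the proof. ∎

Put $R_k=2^k$ and define
$$\mathcal E_K=\{T:\ T\in B_K(R_k)\text{ for infinitely many }k\}.$$
The series $\sum_kR_k^{2q}R_k^{(q-K)\sigma}$ converges when $\sigma>2q/(K-q)$. Hence $\dim_H\mathcal E_K\le2q/(K-q)$.

## 4. Proof of Theorem 1

Fix $T\notin\mathcal E_K$, and write $U=U_T$ and $a=a_T$. Let $\Pi_z$ be the orthogonal projection onto $\ker(U-z)$. Set
$$
N_k=R_k^{K+1},\qquad\Sigma_{z,k}=\frac1{N_k}\sum_{n=0}^{N_k-1}\bar z^{\,n}U^n\qquad(|z|=1).
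$$
These operators are contractions. They satisfy $\|(U-z)\Sigma_{z,k}\|\le2/N_k$ and $\Pi_z\Sigma_{z,k}=\Pi_z$. By the mean ergodic theorem, $\Sigma_{z,k}\to\Pi_z$ strongly.

Call a vector $w$ *$k$-admissible at $z$* if
$$
\|w\|\ge R_k^{-1/2},\qquad\|w\|_m\le R_k^{1/3},\qquad\|(U-z)w\|\le2/N_k .
$$
Then $\|\hat w\|_m\le R_k^{5/6}$ and $\|(U-z)\hat w\|\le2R_k^{-K-1/2}$. For $k\ge6$, the vector $\hat w$ is therefore both an $R_k$-quasimode and an $R_{k-1}$-quasimode. Since $T\notin\mathcal E_K$, we obtain the following.

**Lemma 4.** *There is $k_0\ge6$, independent of $z$, with the following property. If $k\ge k_0$, $w$ is $k$-admissible at $z$, and $w'$ is $k$-admissible or $(k+1)$-admissible at $z$, then $|a(\hat w)-a(\hat w')|\le2^{-k}$.*

We use the lemma in the following form. Suppose $k\ge k_0$ and $w_j$ is $j$-admissible at $z$ for every $j\ge k$. Summing the errors and using (2.2) and $\Lambda\ge1$ gives
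$$
\|\hat w\|_1\le C\|\hat w_k\|_1\quad\text{for every }w\text{ that is }j\text{-admissible at }z\text{ for some }j\ge k. \tag{4.1}
$$
The constant is independent of $z$, $j$, $k$ and the vectors.

Now let $\psi$ be a unit vector satisfying (2.1), and let $\mu$ be its spectral measure for $U$. We have $\|U^n\psi\|_m\le CR_k^{1/4}$ for $0\le n<N_k$. So there is $k_1\ge k_0$ such that, for $k\ge k_1$, the vector $\Sigma_{z,k}\psi$ is $k$-admissible at $z$ unless $z$ lies in
$$S_k=\{z:\ \|\Sigma_{z,k}\psi\|<R_k^{-1/2}\}.$$

**Step 1: $\mu(S_k)\le CR_k^{-1/2}$.** Put $\chi=\mathbf 1_{S_k}(U)\psi$, and consider the finite-rank operator
$$X=\frac1{N_k}\sum_{n=0}^{N_k-1}\langle\,\cdot\,,U^n\chi\rangle\,U^n\psi .$$
Its trace is $\langle\psi,\chi\rangle=\mu(S_k)$. Its Hilbert–Schmidt norm satisfies
$$
\|X\|_{HS}^2=\frac1{N_k^2}\sum_{n,n'}\langle U^n\psi,U^{n'}\psi\rangle\langle U^{n'}\chi,U^n\chi\rangle
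=\int_{S_k}\|\Sigma_{z,k}\psi\|^2\,d\mu(z)\le\frac{\mu(S_k)}{R_k}.
$$
Estimate $\operatorname{tr}(P_LX)$ by the Hilbert–Schmidt inequality. Estimate $\operatorname{tr}((1-P_L)X)$ using $\|(1-P_L)U^n\psi\|\le CL^{-m}R_k^{1/4}$. This gives
$$
\mu(S_k)\le C\big(L^{\nu/2}R_k^{-1/2}+L^{-m}R_k^{1/4}\big)\,\mu(S_k)^{1/2}.
$$
For $L=R_k^{1/(2m)}$ the bracket is at most $2R_k^{-1/4}$, which proves the claim.

**Step 2: $\mu$ is pure point.** By the Borel–Cantelli lemma, $\mu$-almost every $z$ lies in only finitely many $S_k$. For such $z$, (4.1) shows that the normalized vectors $\widehat{\Sigma_{z,k}\psi}$ stay bounded in $\mathcal H^1$ as $k\to\infty$.

By (H1), a subsequence converges in $\mathcal H$. Its limit is a unit eigenvector with eigenvalue $z$. Since $\mathcal H$ is separable, there are only countably many eigenvalues. Hence $\mu$ is pure point, and $\psi=\sum_z\psi_z$ with $\psi_z=\Pi_z\psi$.

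**Step 3: absolute convergence.** Let $Z_k=\{z:\|\psi_z\|\ge R_k^{-1/2}\}$, which is a finite set. Let $k\ge k_1$ and $z\in Z_k$. Since $\|\Sigma_{z,j}\psi\|\ge\|\psi_z\|$, the vector $w_j=\Sigma_{z,j}\psi$ is $j$-admissible for every $j\ge k$. Also $w_j\to\psi_z$. By (4.1), lower semicontinuity of $\|\cdot\|_1$, and interpolation,
$$
\|\hat\psi_z\|_1\le C\|\hat w_k\|_1\le C\|\hat w_k\|_m^{1/m}\le CR_k^{5/(6m)}.
$$
The vectors $\hat\psi_z$ are orthonormal, so (2.3) gives $\#Z_k\le CR_k^{5\nu/(6m)}$. Thus, for $k>k_1$,
$$
\sum_{z\in Z_k\setminus Z_{k-1}}\|\psi_z\|_1\le CR_k^{5(\nu+1)/(6m)-1/2}=CR_k^{-1/12}.
$$
This is summable in $k$. ∎

## 5. Proof of Theorem 2

Choose $K$ with $T\notin\mathcal E_K$, and keep the notation of Section 4. Below, $\varepsilon>0$ is arbitrarily small and may change from line to line. Constants may depend on $\varepsilon$ and on Sobolev indices, but not on $z$, $k$ or the eigenvector considered.

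By (SP), Theorem 1 applies to every vector in $\mathcal H^\infty$. So $U$ has pure point spectrum, and $\Pi_z\mathcal H^\infty\subset\mathcal H^1$ is dense in each eigenspace. Gram–Schmidt gives an orthonormal eigenbasis $(\phi_j)$ contained in $\mathcal H^1$. We shall show that each eigenvector is concentrated near its own energy.

Put $L_k=R_k^{1/(4m)}$ and $Y_{z,k}=\Sigma_{z,k}P_{L_k}$. By (SP),
$$
\|\Sigma_{z,k}\|_{r\to r}+\|Y_{z,k}\|_{r\to r}\le CR_k^\varepsilon\qquad(r\ge0). \tag{5.1}
$$
After enlarging $k_0$, we have for all $k\ge k_0$
$$
\|\Sigma_{z,k}\|_{m\to m}\le R_k^{1/12},\qquad\|Y_{z,k}\|_{0\to m}\le R_k^{1/3}. \tag{5.2}
$$

Fix a unit eigenvector $\phi\in\mathcal H^1$ with eigenvalue $z$. Write $\rho=\|\phi\|_1$ and $Y_k=Y_{z,k}$. Let $k_*$ be the least $k\ge k_0$ with $L_k\ge2\rho$. Then $\rho\le R_{k_*}\le C\rho^{4m}$. For $k\ge k_*$,
$$
\|Y_k\phi-\phi\|\le\|(1-P_{L_k})\phi\|\le\rho/L_k\le\tfrac12 . \tag{5.3}
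$$
In particular, $Y_k\phi$ is $k$-admissible at $z$ for every $k\ge k_*$.

**Step 1: $\|Y_k\|_{0\to1}\le C\rho^{1+\varepsilon}$ for all $k\ge k_*$.** Let $w=Y_kg$ with $\|g\|=1$. If $\|w\|\ge R_k^{-1/2}$, then $w$ is $k$-admissible. Apply (4.1) to the sequence $Y_j\phi$, $j\ge k_*$. By (5.1) and (5.3),
$$\|w\|_1\le\|\hat w\|_1\le C\|Y_{k_*}\phi\|_1\le CR_{k_*}^\varepsilon\rho\le C\rho^{1+\varepsilon}.$$
Otherwise, $\|w\|_1^2\le\|w\|\,\|w\|_2\le R_k^{-1/2+1/3}\le1$.

**Step 2: $\|\phi\|_r\le C\rho^{r+\varepsilon}$ for every integer $r\ge1$.** Let $k\ge k_*$. Interpolate halfway between Step 1 and the bound (5.1) on $\mathcal H^{2\sigma}$. Since $\rho\le R_k$, this gives
$$\|Y_k\|_{\sigma\to\sigma+1/2}\le C\rho^{1/2}R_k^\varepsilon\qquad(\sigma\ge0).$$
Put $f_k=Y_k^{4r}\phi$. Iterating the last estimate gives $\|f_k\|_{2r}\le C\rho^{2r}R_k^\varepsilon$. Since $Y_k$ is a contraction, (5.3) gives $\|f_k-\phi\|\le4r\rho/L_k$. Using $\|u\|_r^2\le\|u\|\,\|u\|_{2r}$, we obtain
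$$
\|f_{k_*}\|_r\le C\rho^rR_{k_*}^\varepsilon,\qquad
\|f_{k+1}-f_k\|_r\le C\rho^r(\rho/L_k)^{1/2}R_k^\varepsilon .
$$
For $\varepsilon<1/(8m)$ the last bounds decrease geometrically in $k$. Their sum over $k\ge k_*$ is at most $C\rho^rR_{k_*}^\varepsilon$. Since $f_k\to\phi$ in $\mathcal H$, the claim follows. In particular, $\phi\in\mathcal H^\infty$.

**Step 3: $\|\phi\|_{-r}\le C\rho^{-r+\varepsilon}$ for every $r\ge m$.** Let $\|g\|_r=1$, and suppose $b=|\langle g,\phi\rangle|>0$. Let $k$ be the least integer $\ge k_0$ with $R_k^{-1/2}\le b$. Then $R_k\le Cb^{-2}$.

Put $w_j=\Sigma_{z,j}g$. Since $|\langle w_j,\phi\rangle|=b$, (5.2) shows that $w_j$ is $j$-admissible for all $j\ge k$. Apply (4.1) to this sequence with $w=Y_j\phi$, and let $j\to\infty$. By lower semicontinuity, interpolation and (5.1),
$$
\rho\le C\|\hat w_k\|_1\le C\|\hat w_k\|_r^{1/r}\le C(R_k^\varepsilon/b)^{1/r}\le Cb^{-(1+2\varepsilon)/r}.
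$$
Hence $b\le C\rho^{-r/(1+2\varepsilon)}$, which proves the claim.

**Step 4: conclusion.** Put $\rho_j=\|\phi_j\|_1$, and define norms that are invariant under $U$ by
$$|u|_r^2=\sum_j\rho_j^{2r}|\langle u,\phi_j\rangle|^2.$$
By (2.3), $\sum_j\rho_j^{-2\nu}<\infty$. Steps 2 and 3, together with Cauchy–Schwarz, give for every integer $n\ge m$
$$\|u\|_n\le C|u|_{n+\nu+1},\qquad|u|_{n-\nu-1}\le C\|u\|_n .$$
The loss $\nu+1$ does not depend on $n$. Interpolating with $|u|_0=\|u\|_0$ and taking $n$ large, we obtain for all $r\ge0$ and $\varepsilon>0$
$$\|u\|_r\le C|u|_{r+\varepsilon},\qquad|u|_r\le C\|u\|_{r+\varepsilon}.$$
For any bounded function $F$, the operator $F(U)$ is diagonal in the basis $(\phi_j)$. Therefore
$$
\|F(U)\|_{r+\varepsilon\to r}\le C_{r,\varepsilon}\sup|F|. \tag{5.4}
$$

Taking $F(z)=z^n$, $n\in\mathbb Z$, and using (H3) within one period gives the bound on solutions.

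Finally, choose a bounded real function $h$ on the unit circle with $e^{-iTh(z)}=z$. Set $H_F=h(U)$ and $\Phi(t)=\mathcal U(t)e^{itH_F}$. Since $\mathcal U(t+T)=\mathcal U(t)U$, the family $\Phi$ is $T$-periodic. The stated mapping properties follow from (5.4) and (H3). ∎

## 6. Proof of Theorem C

We use the standard fact that $x_1:\mathcal H^{r+1/l}\to\mathcal H^r$ is bounded [HM, §2].

### Part (a)

As in the classical construction of Levi and Zehnder [LZ] used in [HM], we apply a sequence of weak kicks. The point here is that one of two opposite short kicks raises the energy of *any* quantum state.

Write $E(t)=\|\psi(t)\|_1^2$, $p=-i\partial_{x_1}$, and $\langle B\rangle=\langle B\psi,\psi\rangle$. For normalized smooth solutions of (1.1),
$$
E'=-\beta\langle p\rangle,\qquad\langle p\rangle'=-\beta-\langle x_1^{2l-1}\rangle. \tag{6.1}
$$
In particular, $|E'|\le2|\beta|E$.

**Lemma 5.** *There is $c_0\in(0,1)$ with the following property. Let $b\ge0$ be smooth and supported in $[0,\tau]$, with $\int b=\eta\le1$. Let $\psi_\pm$ solve (1.1) with $\beta=\pm b$ and the same normalized datum in $\mathcal H^\infty$, of energy $E_0$. If $\tau E_0\le c_0$, then $\max_\pm E_\pm(\tau)\ge E_0+\eta^2/4$.*

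*Proof.* Both propagators are bounded by an absolute constant on $\mathcal H^1$, and hence on $\mathcal H^{1-1/l}$ by interpolation. Duhamel's formula gives $\|\psi_+-\psi_-\|_{1-1/l}\le C\eta E_0^{1/2}$. Therefore
$$
|\langle x_1^{2l-1}\rangle_+-\langle x_1^{2l-1}\rangle_-|
\le\|x_1^{l-1}(\psi_+-\psi_-)\|\,\big(\|x_1^l\psi_+\|+\|x_1^l\psi_-\|\big)\le C\eta E_0 .
$$
By (6.1), $\langle p\rangle_+-\langle p\rangle_-=-2\int_0^tb+O(\tau\eta E_0)$ on $[0,\tau]$. It follows that
$$
E_+(\tau)+E_-(\tau)-2E_0=-\int_0^\tau b\,\big(\langle p\rangle_+-\langle p\rangle_-\big)\,dt=\eta^2\big(1+O(\tau E_0)\big).
$$
This is at least $\eta^2/2$ if $c_0$ is small. ∎

Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$. For $j\ge1$ put
$$g_j=e^2G(2j+1)^2,\qquad\tau_j=c_0/g_j,\qquad\eta_j=j^{-1/4}.$$
Set $\beta=0$ for $t\le1$, and define $\beta$ on $[j,j+1]$ inductively.

- If $E(j)\ge g_j$, put $\beta=0$ there.
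- Otherwise put $\beta(t)=\pm\eta_j\tau_j^{-1}\chi((t-j)/\tau_j)$. Choose the sign by Lemma 5 so that $E(j+1)\ge E(j)+j^{-1/2}/4$.

On $[j,j+1]$ we have $|\beta^{(k)}|\le C_kj^{-1/4}g_j^{k+1}$, which tends to zero as $j\to\infty$. The sequence $E(j)$ is nondecreasing.

Let $n$ be large. If there is no kick at some integer $j\in[n/2,n)$, then $E(n)\ge g_j\ge e^2G(n+1)^2$. If there is a kick at every such $j$, then $E(n)\ge c\sqrt n\ge e^2G(n+1)^2$. In both cases $E(t)\ge e^{-2}E(n)\ge G(t)^2$ on $[n,n+1]$.

Finally, $\|\psi\|_r\ge\|\psi\|_1^r$ for unit vectors and $r\ge1$. ∎

### Part (b)

We combine adiabatic approximation, in the spirit of [Ho, Ne], with a Baire category argument, in the spirit of [CG].

Let $U_{V,T}$ denote the one-period evolution. For $r\in\mathbb N$, let $F_r$ be the set of $(V,T)\in\mathcal V\times(0,\infty)$ such that
$$
\|U_{V,T}^Nu\|_1\le r\,G(N^2)\|u\|_r\qquad\text{for all }N\ge0,\ u\in\mathcal H^\infty. \tag{6.2}
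$$
The operator $U_{V,T}$ is strongly continuous in $(V,T)$ on $L^2$, and $\|\cdot\|_1$ is lower semicontinuous. So $F_r$ is closed.

Outside $\bigcup_rF_r$, the uniform boundedness principle on $\mathcal H^\infty$ gives a solution with the required growth, since $G(NT)\le G(N^2)$ for large $N$. By the Kuratowski–Ulam theorem, it suffices to show that each $F_r$ has empty interior.

Suppose instead that $F_r$ contains $\{V+V':\|V'\|_{C^k}<\epsilon_0\}\times I$, where $I$ is a nondegenerate compact interval.

**Eigenfunctions.** Let $\lambda_n$ and $e_n$ be the eigenvalues and real normalized eigenfunctions of $H_0$. The eigenvalues are simple. With $\alpha=2l/(l+1)\in(1,2)$, one has $\lambda_n\asymp n^\alpha$ and $\lambda_{n+1}-\lambda_n\ge cn^{\alpha-1}$ [HR].

We use only even $n$, for which $e_n$ is even, and choose the sign so that $\kappa_n=e_n(0)>0$. Put $\xi_n=\sqrt{2\lambda_n}$. Variation of constants gives $e_n(x)=\kappa_n(\cos\xi_nx+o(1))$ uniformly on $[-1,1]$.

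Integrating the derivative of $\frac12(e_n')^2+(\lambda_n-\frac1{2l}x^{2l})e_n^2$ over $[0,\infty)$ gives
$$\lambda_n\kappa_n^2=\tfrac12\int|x|^{2l-1}e_n^2\,dx.$$
The virial identity gives $\int x^{2l}e_n^2=\alpha\lambda_n$, and the mapping property of $x$ gives $\int|x|^{2l+1}e_n^2\le C\lambda_n^{1+1/(2l)}$. By Cauchy–Schwarz, $\int|x|^{2l-1}e_n^2\ge c\lambda_n^{1-1/(2l)}$. Hence
$$
\kappa_n\ge cn^{-1/(2l+2)},\qquad\text{and so}\qquad n^{1-\alpha}=o(\kappa_n). \tag{6.3}
$$

**Approximate Floquet solutions.** Let $\mathcal R_n=(H_0-\lambda_n)^{-1}$ on $e_n^\perp$. Then $\|\mathcal R_n\|\le Cn^{1-\alpha}$ and $\|\Lambda^{-1}\mathcal R_n\|\le C\lambda_n^{-1/2}$. For a smooth periodic $w(s)\in e_n^\perp$, put
$$
\mu[w]=\langle V(e_n+w),e_n\rangle,\qquad
\mathcal F[w]=\tfrac iT\partial_sw+(\mu[w]-V)(e_n+w)\in e_n^\perp .
$$
Define $w_0=0$ and $w_{j+1}=\mathcal R_n\mathcal F[w_j]$.

The map $\mathcal F$ is Lipschitz from bounded sets of $C_s^{h+1}L^2$ to $C_s^hL^2$, uniformly in $n$ and $T\in I$. Also, $V$ is bounded on every $\mathcal H^r$, and $\mathcal R_n$ commutes with $\Lambda$. By induction, for all fixed $j\ge1$ and $h\ge0$,
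$$\|w_j-w_{j-1}\|_{C^h_sL^2}=O(n^{j(1-\alpha)}),\qquad\|w_j\|_{C^h_s\mathcal H^r}=O(n^r).$$

Fix a large integer $J$, to be chosen below, and put $\delta=n^{J(1-\alpha)}$. The function
$$\exp\Big(-iT\int_0^s(\lambda_n+\mu[w_J])\Big)\,(e_n+w_J(s))$$
solves $i\partial_su=T(H_0+V)u$ with an error of size $O(\|\mathcal F[w_J]-\mathcal F[w_{J-1}]\|)=O(\delta)$. Put
$$\varphi_n=e_n+w_J(0)\in\mathcal H^\infty,\qquad\vartheta_n(s)=T\lambda_ns+T\operatorname{Re}\int_0^s\mu[w_J].$$
Write $U=U_{V,T}$, and let $U(s,0)$ be the corresponding propagator. Duhamel's formula and unitarity give the first estimate below, and the bounds above give the other two:
$$
\|(U-e^{-i\vartheta_n(1)})\varphi_n\|=O(\delta),\qquad\|\varphi_n\|_r=O(n^r),\qquad\|\varphi_n\|_{-1}=O(n^{-l/(l+1)}). \tag{6.4}
$$
Since $\operatorname{Im}\mu[w_J]=O(n^{1-\alpha})$, (6.3) also gives, uniformly for $s\in[0,1]$,
$$
U(s,0)\varphi_n=\kappa_n\big(e^{-i\vartheta_n(s)}\cos\xi_nx+o(1)\big)\quad\text{in }L^2(-1,1). \tag{6.5}
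$$

**Creating a resonance.** Let $n'=n^{3r+4}$ and $\Theta=\vartheta_{n'}-\vartheta_n$. The number $\Theta(1)=T(\lambda_{n'}-\lambda_n)+O(1)$ depends continuously on $T$. For large $n$ we can therefore choose $T\in I$ with $\Theta(1)\in2\pi\mathbb Z$. Then $\varphi_n$ and $\varphi_{n'}$ have the same approximate eigenvalue.

Fix a nonzero $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$, and set
$$V_1(s,x)=\chi(x)\cos(\xi_nx)\cos(\xi_{n'}x)\cos\Theta(s).$$
Because $\Theta'$ is periodic and $\Theta(1)\in2\pi\mathbb Z$, we have $V_1\in\mathcal V$. Moreover $|V_1|\le1$ and $\|V_1\|_{C^k}=O(\lambda_{n'}^k)$.

Let $B=\int_0^1U(s,0)^*V_1(s)U(s,0)\,ds$. Since $\Theta'\to\infty$ uniformly and $\Theta''=O(1)$, (6.5) gives
$$\langle B\varphi_n,\varphi_{n'}\rangle=\kappa_n\kappa_{n'}\Big(\tfrac18\int\chi+o(1)\Big).$$
By (6.3), its modulus is at least $g:=c\,(nn')^{-1/(2l+2)}$.

Put $\epsilon=n^{-Q}$. Choose $Q$ so large that $\epsilon\lambda_{n'}^k\to0$ and $\epsilon/g\to0$. Then choose $J$ so large that $\delta/\epsilon\to0$.

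Let $\widetilde U=U_{V+\epsilon V_1,T}$. Duhamel's formula, applied twice, gives
$$\widetilde U^N-U^N=-i\epsilon T\sum_{j=0}^{N-1}U^{N-j}BU^j+O(\epsilon^2N^2)$$
in operator norm on $L^2$. By (6.4),
$$
|\langle(\widetilde U^N-U^N)\varphi_n,\varphi_{n'}\rangle|\ge\epsilon TN\,(g-CN\delta)-C\epsilon^2N^2 .
$$
Take $N=\lfloor c_1g/\epsilon\rfloor$ with $c_1>0$ small. For large $n$ the right side is at least $cg^2$.

Both $(V,T)$ and $(V+\epsilon V_1,T)$ lie in $F_r$. By (6.2) and (6.4), the left side is at most $CG(N^2)\,n^r(n')^{-l/(l+1)}$. Consequently
$$
CG(N^2)\,n^r\ge(n')^{(l-1)/(l+1)}\,n^{-1/(l+1)}\ge(n'/n)^{1/3}=n^{r+1}.
$$
But $N\le n^Q$, so $G(N^2)=o(n)$. This is a contradiction for large $n$. ∎
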